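\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}

\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cG{\mathcal{G}}
\def\cS{\mathcal{S}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{Optimal mixing rates for steady area-preserving flows on the two-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how fast a time-independent, divergence-free, Lipschitz velocity field on the two-torus can mix. For a non-decreasing function $\omega$, the geometric mixing scale of a passive scalar can decay as fast as $e^{-\omega(t)}$ if and only if $\int_1^\infty \omega(t)^2t^{-2}\,dt<\infty$. In particular, the rate $\exp(-t^\beta)$ occurs exactly when $\beta<1/2$.

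The fields achieving these rates are $C^1$, and smooth outside a segment. We also show that $C^{1,\gamma}$ fields mix at most polynomially, and that the uniform $H^1\to H^{-1}$ mixing rate of a steady Lipschitz field is never integrable in time.

These results contrast with the case of a single-valued stream function, where mixing is known to be limited by the rate $1/t$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Steady area-preserving flows on the torus}
By a \emph{steady field} we mean a Lipschitz, divergence-free vector field $u$ on $\T^2=\R^2/\Z^2$ that does not depend on time. It transports a passive scalar according to
\[
\partial_t\rho+u\cdot\nabla\rho=0,\qquad \rho(0)=\rho_0 .
\]
We write $(\phi_t)$ for the flow of $W:=-u$, so that $\rho(t)=\rho_0\circ\phi_t$.

Locally $W=(\partial_yH,-\partial_xH)$ for a stream function $H$. If $W$ has mean zero, then $H$ is a function on the torus and the scalar is sheared along closed streamlines. Otherwise $H$ is multivalued. When the mean has irrational slope, streamlines can be dense, and the flow is described by a circle rotation together with a return time that blows up at the fixed points. Kochergin \cite{Koc} and Sinai--Khanin \cite{SK} showed that such singularities can make the flow mixing, on the whole torus and on its minimal component respectively.

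\subsection{Mixing scales and mixing rates}
Let $\cA_r\rho(z)$ be the average of $\rho$ over the disc of radius $r$ centered at $z$. Following Bressan \cite{Bre}, the \emph{geometric mixing scale} of a bounded mean-zero function, with accuracy $\kappa\in(0,1)$, is
\[
\cG_\kappa(\rho):=\inf\{r>0:\ \|\cA_r\rho\|_\infty\le\kappa\|\rho\|_\infty\}.
\]
A second common measure of mixing is the norm $\|\rho\|_{\dot H^{-1}}$. We denote by $\Gamma(t)$ the best constant in the inequality $\|\rho(t)\|_{\dot H^{-1}}\le\Gamma(t)\|\rho_0\|_{\dot H^1}$, over all mean-zero data.

By Gronwall's inequality, a Lipschitz field cannot mix faster than exponentially, and Crippa--De Lellis \cite{CDL} extended this to Sobolev fields. For time-dependent fields the exponential rate is attained \cite{ACM,YZ,EZ}, even by time-periodic Lipschitz ones \cite{ELM}.

For steady fields with a single-valued stream function, mixing is much slower. Bonicatto--Marconi \cite{BM} proved lower bounds of order $1/t$ for compactly supported fields in the plane. Bru\`e--Coti Zelati--Marconi \cite{BCM} treated Hamiltonians on compact surfaces; see \cite{HLZ} for recent results on mixing along closed streamlines. On the basis of the Hamiltonian case, the survey \cite[\S2]{CCIM} concludes that faster mixing requires time dependence.

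These arguments do not apply when the mean of the field is irrational. The quantitative results in that setting concern smooth flows with finitely many fixed points. Fayad \cite{Fay01} obtained polynomial decay of correlations for a class of Kochergin flows. For non-degenerate saddles, Ravotti \cite{Rav} proved logarithmic upper bounds and Lorenzo-Laguno \cite{LL} logarithmic lower bounds. In all these examples, most nearby orbits separate at a polynomial rate. To our knowledge, the fastest rate available to a steady field on $\T^2$ had not been determined: no super-polynomial example was known, and the general lower bound was exponential.

\subsection{Main results}
We call a non-decreasing function $\omega:[0,\infty)\to[0,\infty)$ \emph{admissible} if
\begin{equation}\label{eq:adm}
\int_1^\infty\frac{\omega(t)^2}{t^2}\,dt<\infty .
\end{equation}

\begin{Main}\label{thm:A}
Let $\omega$ be admissible. There is a steady field $u\in C^1(\T^2)$, which vanishes exactly on the segment $\cS=\{0\}\times[-\frac18,\frac18]$ and is $C^\infty$ elsewhere, with the following properties. For every mean-zero $\rho_0\in L^2$,
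\[
\lim_{t\to\infty}\ \sup_{e^{-\omega(t)}\le r\le1/4}\|\cA_r\rho(t)\|_2=0 .
\]
If $\rho_0$ is also continuous, then
\[
\limsup_{t\to\infty}\ \sup_{e^{-\omega(t)}\le r\le1/4}\|\cA_r\rho(t)\|_\infty\le\max_{\cS}|\rho_0| .
\]
\end{Main}

Thus $\cG_\kappa(\rho(t))\le e^{-\omega(t)}$ for large $t$ whenever $\rho_0\ne0$ is continuous, has mean zero and vanishes on $\cS$. An example is $\rho_0=\sin2\pi x$. Since $\|\cA_r\rho-\rho\|_2\le Cr\|\nabla\rho\|_2$, the theorem also gives $\|\nabla\rho(t)\|_2\ge ce^{\omega(t)}$ for every non-constant datum in $H^1$ and all large $t$.

The next result shows that no steady field does better, for any datum.

\begin{Main}\label{thm:B}
Let $u$ be a steady field, $\rho_0\in L^2$ and $\delta>0$. There is an admissible $\omega$ such that
\[
\|\cA_r\rho(t)-\rho(t)\|_2\le\delta\qquad\text{for all }t\ge0\text{ and }r\le e^{-\omega(t)} .
\]
\end{Main}

\begin{corollary}\label{cor}
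Let $\omega\ge0$ be non-decreasing and $\kappa\in(0,1)$. There exist a steady field and a bounded mean-zero $\rho_0\ne0$ with $\cG_\kappa(\rho(t))\le e^{-\omega(t)}$ for all large $t$ if and only if \eqref{eq:adm} holds.
\end{corollary}

For instance, the rate $\exp(-\sqrt t/\log^at)$ occurs exactly when $a>1/2$. The regularity in Theorem \ref{thm:A} cannot be improved on the H\"older scale.

\begin{Main}\label{thm:C}
If $u\in C^{1,\gamma}$ with $0<\gamma\le1$, then Theorem \ref{thm:B} holds with $e^{-\omega(t)}=c(1+t)^{-4-3/\gamma}$ for some $c>0$.
\end{Main}

We have not tried to optimize this exponent. Our last result shows that the rate $\Gamma$ behaves differently from the geometric scale. For $\Gamma$, the exponent $1$ of \cite{BM,BCM} cannot be exceeded, whatever the mean of the field.

\begin{Main}\label{thm:D}
For every steady field, $\int_0^\infty\Gamma(t)\,dt=\infty$.
\end{Main}

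Our proofs share two ingredients with \cite{LL}. The first is to follow orbits that keep away from the fixed points, and to compute their shear in a frame moving with the flow. We use it for Theorems \ref{thm:B} and \ref{thm:C}. The new input is a sharp estimate for the flux through the regions of low speed (Lemma \ref{lem:sard}). This is a quantitative Sard theorem at the critical regularity $C^{1,1}$; compare \cite{Yom,Bat,BKK}.

The second ingredient rules out cancellations in the Birkhoff sums of the return time. It is the near-periodicity of the rotation at its denominators. We use it for Theorem \ref{thm:A}. Return times oscillating at the denominators of the rotation are a classical device; see \cite{Fay02}. The difficulty here is to realize them, at stretched exponential frequencies, with a $C^1$ field. For this we use a smooth finite-depth version of Whitney's counterexample to Sard's theorem \cite{Whi}, in the sum-of-Cantor-sets form due to Grinberg \cite{Gri}. Related constructions for transport equations appear in \cite{ABC}.

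\subsection{Organization of the paper}
Section \ref{sec:prelim} contains the shear estimates and two statements about orbits, Theorems \ref{thm:invariance} and \ref{thm:speed}. In Section \ref{sec:reduction} we deduce Theorems \ref{thm:A}--\ref{thm:C} and Corollary \ref{cor} from them. The flow of Theorem \ref{thm:invariance} is built in Section \ref{sec:construction} and analyzed in Section \ref{sec:proofinv}. Theorem \ref{thm:speed} is proved in Section \ref{sec:sard} and Theorem \ref{thm:D} in Section \ref{sec:D}. The shear estimates are proved in Appendix \ref{app}.

\section{Preliminaries and reduction to statements on orbits}\label{sec:prelim}

\subsection{Shear along an orbit}
Let $v:=|W|$ be the speed, and set $Z:=\nabla H/|\nabla H|^2$ where $v\neq0$. The fields $W$ and $Z$ are orthogonal, with lengths $v$ and $1/v$. In the next two lemmas, the constants depend only on the Lipschitz norm of $W$, and $0<\sigma\le1$.

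\begin{lemma}\label{lem:sep}
Suppose that $v(\phi_sz)\ge\sigma$ for $0\le s\le t$, and that $|z'-z|\le c\sigma^3/(1+t)$. Then
\[
|\phi_tz'-\phi_tz|\le C(1+t)\sigma^{-2}|z'-z| .
\]
\end{lemma}

\begin{lemma}\label{lem:weighted}
Let $T$ be a smooth positive hitting time, defined near $z$, of a curve tangent to $Z$. Let $0\le\Psi\le1$ be smooth, and assume that $W$ is smooth near the arc $\{\phi_sz:0\le s\le T(z)\}$. If $v\ge\sigma$ at $z$ and at all points of the arc in $\supp\Psi$, then $R(z):=\int_0^{T(z)}\Psi(\phi_sz)\,ds$ satisfies
\[
|\nabla R(z)|\le C(1+T(z))(1+\|\nabla\Psi\|_\infty)\sigma^{-2}.
\]
\end{lemma}

\subsection{Orbit version of Theorem \ref{thm:A}}
We will show that the images of small discs become invariant under the flow.

\begin{theorem}\label{thm:invariance}
Let $\omega$ be admissible. There is a divergence-free field $W\in C^1(\T^2)$, vanishing exactly on $\cS$ and smooth elsewhere, such that:
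\begin{itemize}
\item[(i)] every finite invariant measure on $\T^2\setminus\cS$ is a multiple of the area;
\item[(ii)] for every $f\in C_c^\infty(\T^2\setminus\cS)$,
\[
\frac1{|B|}\int_B(W\cdot\nabla f)\circ\phi_t\longrightarrow0\qquad\text{as }t\to\infty,
\]
uniformly over the discs $B$ with radius in $[e^{-\omega(t)},1/4]$.
\end{itemize}
\end{theorem}

\subsection{Orbit version of Theorems \ref{thm:B} and \ref{thm:C}}
The lower bounds follow from the fact that few orbits become very slow.

\begin{theorem}\label{thm:speed}
Let $W$ be a steady field and $\sigma_0,\delta>0$. There is an admissible function $J$ such that, for all $t\ge0$,
\[
\Bigl|\Bigl\{z:\ v(z)\ge\sigma_0,\ \min_{0\le s\le t}v(\phi_sz)\le e^{-J(t)}\Bigr\}\Bigr|\le\delta .
\]
If $W\in C^{1,\gamma}$, one can take $e^{-J(t)}=c(1+t)^{-1-1/\gamma}$.
\end{theorem}

\subsection{Notation}
We write $|E|$ for Lebesgue measure and $\|h\|$ for the distance from $h$ to $\Z$. Squares have sides parallel to the axes. The positive constants $c,C$ may change from line to line, and never depend on $t$.

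\section{Reduction of Theorems \ref{thm:A}--\ref{thm:C} to Theorems \ref{thm:invariance} and \ref{thm:speed}}\label{sec:reduction}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $u=-W$, with $W$ from Theorem \ref{thm:invariance}. Let $t_k\to\infty$, and let $B_k$ be discs with radii in $[e^{-\omega(t_k)},1/4]$. Let $\mu$ be a weak limit of the images under $\phi_{t_k}$ of the normalized area on $B_k$.

By (ii), $\int W\cdot\nabla f\,d\mu=0$ for all $f\in C_c^\infty(\T^2\setminus\cS)$. This class of functions is preserved by the flow, so the restriction of $\mu$ to $\T^2\setminus\cS$ is invariant. By (i), it is a multiple of the area. Hence $|\int\rho_0\,d\mu|\le\max_\cS|\rho_0|$ for continuous mean-zero $\rho_0$, which proves the second assertion.

The first assertion follows by approximation. Indeed, the maps $\rho_0\mapsto\cA_r\rho(t)$ are contractions of $L^2$, and continuous mean-zero functions vanishing on $\cS$ are dense among mean-zero functions.
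\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:B} and \ref{thm:C}]
By approximation in $L^2$, we may assume that $\rho_0$ is Lipschitz. Fix a small $\delta'>0$ and choose $\sigma_0$ with $|\{0<v<\sigma_0\}|\le\delta'$. Let $J$ be given by Theorem \ref{thm:speed} for $\sigma_0$ and $\delta'$. Define $\omega$ by
\[
e^{-\omega(t)}=c'e^{-3J(t)}/(1+t),
\]
with $c'$ small. This function is admissible, and in the $C^{1,\gamma}$ case it has the form stated in Theorem \ref{thm:C}.

Let $r\le e^{-\omega(t)}$. Choose $z$ uniformly in $\T^2$, and then $z'$ uniformly in the disc of radius $r$ around $z$. The probability that $v(z)=0\neq v(z')$ tends to $0$ with $r$, by continuity of translations in $L^1$. So, outside an event of probability $3\delta'$, either both points are fixed or Lemma \ref{lem:sep} applies with $\sigma=e^{-J(t)}$. In both cases $|\phi_tz'-\phi_tz|\le Cc'$. Therefore
\[
\|\cA_r\rho(t)-\rho(t)\|_2^2\le(Cc'\|\nabla\rho_0\|_\infty)^2+12\delta'\|\rho_0\|_\infty^2,
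\]
which is at most $\delta^2$ when $\delta'$ and $c'$ are small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Sufficiency follows from Theorem \ref{thm:A}. For necessity, let $E=\{|\rho_0|\ge\frac{1+\kappa}2\|\rho_0\|_\infty\}$, a set of positive measure. If $\|\cA_r\rho(t)\|_\infty\le\kappa\|\rho_0\|_\infty$, then
\[
\|\cA_r\rho(t)-\rho(t)\|_2\ge\tfrac{1-\kappa}2\|\rho_0\|_\infty|E|^{1/2}.
\]
Theorem \ref{thm:B}, with a smaller $\delta$, gives an admissible $\omega'$ with $\cG_\kappa(\rho(t))\ge e^{-\omega'(t)}$. Hence $\omega(t)\le\omega'(t)$ for large $t$.
\end{proof}

\section{Construction of the flow}\label{sec:construction}

The building block is a modification of the uniform horizontal flow, which we call a \emph{wall}. Each streamline in a given window crosses the wall in bounded time, but passes through a spot where the speed is about $2^{-m}$. The crossing time oscillates, as a function of the streamline, with frequency about $m^24^m$. The cost is a Lipschitz constant of order $m^2$.

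\subsection{The wall}
Fix integers $m\ge2$ and $K\ge1$, and a number $\Omega\in[m^24^m,2m^24^m]$. The constants in this subsection and the next do not depend on them.

Let $\nu_1$ be the law of $\sum_{i\ge1}d_i4^{-i}$, where the $d_i$ are independent and uniform on $\{0,1\}$. Take the image of $\nu_1$ under $X\mapsto2X$, and let $\nu_2$ be the sum of its translates by $-K,\dots,K-1$. Denote the supports by $\cC_1$ and $\cC_2$. Every digit in base four is uniquely of the form $d+2d'$ with $d,d'\in\{0,1\}$, so
\begin{equation}\label{eq:conv}
\nu_1*\nu_2\ \text{ is Lebesgue measure on }[-K,K].
\end{equation}

Let $U$ be a smooth probability density that is positive exactly on $(-1,1)$. Put $U_i(X)=4^iU(4^iX)$ and $V_{j,i}=\nu_j*U_i$, for $j=1,2$. An interval of radius $4^{-i}$ has $\nu_j$-mass at most $C2^{-i}$, and at least $2^{-i}$ if its center is in $\cC_j$. Hence $V_{j,i}$ vanishes outside the $4^{-i}$-neighborhood of $\cC_j$, and
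\begin{equation}\label{eq:V}
V_{j,i}\le C2^i,\qquad|V_{j,i}'|\le C8^i,\qquad V_{j,i-1}\ge c2^i\ \text{ on this neighborhood}\quad(i\ge1).
\end{equation}
Let $\mu_i=\frac1m+2^{i-m}$ for $0\le i\le m$. Then $\mu_i/2\le\mu_{i-1}\le\mu_i$, $\mu_m\ge1$ and $\sum_i\mu_i\le4$. For a small absolute constant $\beta>0$, define
\[
p_j(X)=\beta\Bigl(\sum_{i=0}^m\mu_iV_{j,i}(X)+V_{j,m}(X)\cos2\pi\Omega X\Bigr)\ge0,\qquad w_j=1+p_j-p_j*U .
\]
The integral of $p_j$ over any unit interval is at most $C\beta$, and $w_j-1$ has integral zero. Choose $\beta$ so that
\[
w_j\ge\tfrac12+p_j,\qquad\Bigl|\int_{-\infty}^X(w_j-1)\Bigr|\le\tfrac1{10}\quad\text{for all }X.
\]
Let $P_j$ be the inverse of $X\mapsto X+\int_{-\infty}^X(w_j-1)$. Then $P_j'=1/(w_j\circ P_j)$ and $|P_j-\mathrm{id}|\le\frac1{10}$. Moreover, $P_1$ is the identity outside $(-3,3)$, and $P_2$ is the identity outside $(-K-3,K+3)$.

Choose smooth cutoffs with values in $[0,1]$ and bounded second derivatives, as follows:
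\begin{itemize}
\item $\chi_1=1$ on $[-4,4]$, and $\supp\chi_1\subset(-5,5)$;
\item $\chi_2=1$ on $[-3,3]$, $\supp\chi_2\subset(-4,4)$, and $|\chi_2'|\le2$;
\item $\zeta=1$ on $[-K-20,K+20]$, $\supp\zeta\subset(-K-40,K+40)$, and $|\zeta'|\le\frac1{10}$.
\end{itemize}
The wall is the flow of $(\partial_yG,-\partial_xG)$, where
\[
G(x,y)=y+\zeta(y)\chi_1(x)P_1(x)+\chi_2(x)\bigl(P_2(y)-y\bigr).
\]
Its \emph{core} is the rectangle $[-3,3]\times[-K-20,K+20]$. There we use the coordinates $X=P_1(x)$ and $Y=P_2(y)$. In the core,
\begin{equation}\label{eq:core}
G=X+Y,\qquad\nabla G=\Bigl(\frac1{w_1(X)},\frac1{w_2(Y)}\Bigr),\qquad dt=w_1(X)w_2(Y)\,dX\ \text{ along orbits}.
\end{equation}

\begin{lemma}\label{lem:wall}
The function $G-y$ is smooth and supported in $(-5,5)\times(-K-40,K+40)$, and
\[
\partial_yG>0,\qquad c2^{-m}\le|\nabla G|\le C,\qquad|D^2G|\le Cm^2 .
\]
Outside the core, $|\nabla G|\ge\frac12$. Every orbit crosses the strip $|x|\le5$ in time at most $C$.
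\end{lemma}

\begin{proof}
If $|y|\le K+20$, then $\partial_yG=1-\chi_2+\chi_2P_2'>0$. If $|x|\ge4$ or $|y|\ge K+3$, then $\partial_yG=1+\zeta'\chi_1P_1\ge\frac12$. If $3\le|x|\le4$ and $|y|\le K+20$, then $\partial_xG=1+\chi_2'(P_2-y)\ge\frac12$. Together with $\frac12\le w_j\le C2^m$, this proves the first-order bounds.

For the second derivatives, it suffices to bound $|P_j''|=(|w_j'|/w_j^3)\circ P_j$. At a given point, let $i$ be the largest index in $\{1,\dots,m\}$ with $V_{j,i}\ne0$. If there is none, then $|w_j'|\le C$. Otherwise \eqref{eq:V} gives
\[
w_j\ge c(1+\mu_i2^i),\qquad|w_j'|\le C\bigl(1+\mu_i8^i+\mathbf 1_{\{i=m\}}m^28^m\bigr).
\]
Since $\mu_i\ge1/m$ and $\mu_m\ge1$, we get $|P_j''|\le Cm^2$.

Finally, $|G-y|\le6$. An orbit $\{G=h\}$ with $|h|>K+9$ therefore stays in $|y|\ge K+3$, where $\dot x\ge\frac12$. Any other orbit stays in $|y|\le K+15$. By \eqref{eq:core} and \eqref{eq:conv}, its time in the core is at most
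\[
\int_{-3}^3(1+p_1(X))(1+p_2(h-X))\,dX\le C .
\]
In $3\le|x|\le4$ it has $\dot y\le-\frac12$, while $y$ ranges over an interval of length $12$. In $|x|\ge4$ it has $\dot x\ge\frac12$.
\end{proof}

\subsection{Passage through a wall}
We now isolate the part of the crossing time that comes from the slow spot.

\begin{lemma}\label{lem:passage}
Let $l\ge2$ be an integer with $3l<m$. There is a smooth function $0\le\Psi\le1$, supported in the core, such that $|\nabla\Psi|\le C4^{3l}$ and $|\nabla G|\ge c2^{-3l}$ on $\supp(1-\Psi)$. There is also a function $\Theta$ on $\R$, with Lipschitz constant $C8^{3l}$, such that the following holds whenever $h$ is at distance more than $4^{1-3l}$ from $4^{-l}\Z$.
\begin{itemize}
\item[(i)] If $|h|>K$, then $\Psi$ vanishes on the orbit $\{G=h\}$.
\item[(ii)] If $|h|<K$, then the orbit meets $\supp\Psi$ only within one arc, on which $|\nabla G|\le Cm2^{-l}$. Moreover,
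\[
0<\int_{\{G=h\}}\Psi\,dt=\tfrac12\beta^2\cos2\pi\Omega h+\Theta(h)+O(m^{-16}).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\psi_j$ be a cutoff equal to $1$ within distance $4^{-3l}$ of $\cC_j$, vanishing beyond twice that distance, with $|\psi_j'|\le C4^{3l}$. Set $\Psi=\psi_1(X)\psi_2(Y)$. At a point of the core in $\supp(1-\Psi)$, one of $X,Y$ is at distance at least $4^{-3l}$ from its Cantor set. The corresponding $w_j$ is then at most $C2^{3l}$, which gives the lower bound on $|\nabla G|$.

Suppose that a point $(X,Y)$ of the orbit lies in $\supp\Psi$. There are $X'\in\cC_1$ and $Y'\in\cC_2$ within $2\cdot4^{-3l}$ of $X$ and $Y$. The sum $X'+Y'$ lies in $[-K,K]$, and in the same component of $\R\setminus4^{-l}\Z$ as $h$. This proves (i).

Let $a\in\cC_1$ and $b\in\cC_2$ be the truncations of $X'$ and $Y'$ after $l$ digits. Then $a+b$ is the left endpoint of that component. This determines $a$ and $b$, by uniqueness of the decomposition of digits. So the orbit meets $\supp\Psi$ only inside the rectangle
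\[
|X-a|\le4^{-l},\qquad|Y-b|\le4^{-l},
\]
which it crosses along one arc. In this rectangle $w_j\ge c2^l/m$ by \eqref{eq:V}, so $|\nabla G|\le Cm2^{-l}$.

By \eqref{eq:core}, the integral in (ii) equals $(\psi_1w_1)*(\psi_2w_2)(h)$. It is positive because $h\in\cC_1+\cC_2$. Write $\psi_jw_j=g_j+\hat p_j$, where
\[
\hat p_j(X)=\beta\Bigl(\sum_{i=3l}^m\mu_iV_{j,i}(X)+V_{j,m}(X)\cos2\pi\Omega X\Bigr).
\]
Then $|g_j'|\le C8^{3l}$. All four functions $g_j,\hat p_j$ have bounded $L^1$ norm on unit intervals, and those with $j=1$ are supported in $[-1,1]$. Hence the three convolutions containing some $g_j$ are $C8^{3l}$-Lipschitz.

It remains to expand $\hat p_1*\hat p_2(h)$. By \eqref{eq:conv}, $V_{1,i}*V_{2,i'}(h)=1$ for $i,i'\ge3l$. So the terms without a cosine add up to a constant, which we include in $\Theta$. The term with two cosines contributes $\frac12\beta^2\cos2\pi\Omega h$, by the product formula for cosines. What is left is a combination, with bounded total weight, of integrals
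\[
\int V_{1,i}(X)V_{2,i'}(h-X)\cos(2\pi k\Omega X+\vartheta)\,dX,\qquad k\in\{1,2\}.
\]
By \eqref{eq:conv}, $|V_{1,i}^{(e)}|*|V_{2,i'}^{(e')}|\le C4^{m(e+e')}$ for derivatives of orders $e,e'\le8$. Integrating by parts eight times bounds each integral by $C(4^m/\Omega)^8\le Cm^{-16}$.
\end{proof}

\subsection{Choice of the parameters}
Enlarging $\omega$, we may assume that $\omega(t)\ge t^{1/4}$. Condition \eqref{eq:adm} says that the sequence $2^{-n/2}\omega(2^n)$ is in $\ell^2$. Put
\[
m_n=\sum_{k=1}^n\Bigl\lceil L_k\sum_{j\ge0}2^{-j}\omega(2^{k+j})\Bigr\rceil,
\]
where $L_k\ge1$ tends to infinity slowly enough. Young's convolution inequality, applied twice, gives the first of the following properties; the other two are immediate:
\begin{equation}\label{eq:m}
\sum_nm_n^22^{-n}<\infty,\qquad m_n-m_{n-1}\ge2^{n/4},\qquad\frac{m_n}{\omega(2^{n+j})}\to\infty\ \text{ for each fixed }j .
\end{equation}
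This is the only use of \eqref{eq:adm} in the construction. Next choose widths $r_n$ such that $K_n:=1/(16r_n)$ is an integer and
\begin{equation}\label{eq:r}
\sum_nr_n<\infty,\qquad r_n\ge cn^{-2},\qquad m_n^22^{-n}/r_n\to0 .
\end{equation}
From now on we use only indices $n\ge n_*$, with $n_*$ so large that $\sum_{n\ge n_*}r_n<10^{-3}$.

Let $\alpha=(\sqrt5-1)/2$ and $\lambda_n=2^{-n}r_n$. Choose a Fibonacci number $q_n$ such that $\Omega_n:=q_n\lambda_n$ lies in $[m_n^24^{m_n},2m_n^24^{m_n}]$. Then
\begin{equation}\label{eq:q}
\|q_n\alpha\|\le1/q_n,\qquad q_n\ge4^{m_n},\qquad4^nq_{n-1}=o(q_n).
\end{equation}
Let $G_n$ be the wall with parameters $m_n,K_n,\Omega_n$.

\subsection{The vector field}
We work on the fundamental domain $[-\frac12,\frac12]^2$. Place intervals $I_n\subset(0,\frac18)$ of length $10r_n$, decreasing to $0$, with a gap of length $r_n$ between $I_{n+1}$ and $I_n$. Let $x_n$ be the center of $I_n$. Choose three smooth functions.
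\begin{itemize}
\item The function $a(x)$ is even and non-decreasing for $x\ge0$. It equals $2^{-n}$ on $I_n$, and $1$ for $|x|\ge\frac14$. By \eqref{eq:r}, it can be taken smooth and flat at $0$, its only zero.
\item The function $g(y)$ is odd and vanishes on $[-\frac18,\frac18]$. It equals $\exp(-1/(y-\frac18))$ just to the right of $\frac18$, and $y$ near $\frac12$. It has $g'>0$ on $(\frac18,\frac12]$. In particular, $g'\ge cg\log^2g$ there.
\item The function $b(x)$ vanishes for $x\le\frac14$, and equals $1$ near $\frac12$.
\end{itemize}
Set
\[
H_0(x,y)=a(x)y+(1-a(x))g(y)-\alpha b(x).
\]
On the rectangle $I_n\times[-\frac18,\frac18]$ we have $H_0=2^{-n}y$. There we define
\[
H(x,y)=\lambda_nG_n\Bigl(\frac{x-x_n}{r_n},\frac y{r_n}\Bigr),
\]
and we call this rectangle the $n$-th wall. Elsewhere we put $H=H_0$. Compared with the model, speeds in the $n$-th wall are multiplied by $2^{-n}$ and times by $r_n2^n$. The values of $H$ in it lie in $[-2^{-n-3},2^{-n-3}]$, and the window $|h|<K_n$ becomes $|H|<2^{-n-4}$.

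By Lemma \ref{lem:wall}, the difference $H-H_0$ has $C^2$ norm at most $Cm_n^22^{-n}/r_n$ on the $n$-th wall. This tends to $0$ by \eqref{eq:r}. The walls are disjoint and accumulate only on $\cS$. So $W=(\partial_yH,-\partial_xH)$ is a $C^1$ divergence-free field on $\T^2$, smooth outside $\cS$. It vanishes on $\cS$, and $\dot x>0$ everywhere else.

Let $\Sigma=\{x=\pm\frac12\}$, parametrized by $y$. Near $\Sigma$ we have $\nabla H=(0,1)$, so $Z$ is tangent to $\Sigma$. We call the passage of an orbit from $x=-\frac12$ to $x=\frac12$ an \emph{excursion}. The function $H$ is constant along it, and we call this constant, taken modulo $1$, its \emph{value}. An excursion of value $h\neq0$ starts at $y=h$ and ends at $y=h+\alpha$. Thus the return map to $\Sigma$ is the rotation by $\alpha$. Every excursion takes time at least $\frac12$.

\begin{proof}[Proof of Theorem \ref{thm:invariance}(i)]
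Every orbit outside $\cS$ meets $\Sigma$. By Poincar\'e recurrence, a finite invariant measure on $\T^2\setminus\cS$ is carried by the orbits that return to $\Sigma$ infinitely often in both directions. It therefore induces a finite measure on $\Sigma$ that is invariant under the rotation. The induced measure is a multiple of Lebesgue measure, and it determines the original one.
\end{proof}

\subsection{Bounds on the Birkhoff sums}
Let $\varphi(h)$ be the duration of the excursion of value $h$.

\begin{lemma}\label{lem:long}
On an excursion of value $h$, the speed outside the walls is at least $c\|h\|$, and $\varphi(h)\le C/\|h\|$. Moreover, there is $C_0$ with the following property, for every $n\ge n_*$. An orbit arc that ends on $\Sigma$ and lasts longer than $C_02^n$ crosses the $n$-th wall completely, during an excursion whose value satisfies $\|h\|<2^{-n-4}$.
\end{lemma}

\begin{proof}
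Outside the walls, $\dot x=a+(1-a)g'\ge a(x)$. Suppose that $a(x)\le\|h\|$ at a point of the excursion. Then $|ay|\le\|h\|/2$, so $|g(y)|\ge\|h\|/2$, and hence $\dot x\ge c\|h\|\log^2\|h\|$. This gives the bound on the speed. Since the $n$-th wall is crossed in time at most $Cr_n2^n$, we also get
\[
\varphi(h)\le\frac C{\|h\|\log^2\|h\|}+C\int_{-1/2}^{1/2}\frac{\mathbf 1_{\{\|h\|\le a(x)\}}}{a(x)}\,dx .
\]
The right-hand side is bounded by an integrable function $\bar\varphi(h)$ that is non-increasing in $\|h\|$. In particular, $\varphi(h)\le C/\|h\|$.

Now take an arc that ends on $\Sigma$ and contains no crossing of the stated kind. Its complete excursions have consecutive values $h+j\alpha$, all at distance at least $2^{-n-4}$ from $0$. As $\alpha$ is badly approximable, there are at most $C2^n$ of them, and they are $c2^{-n}$-separated. Their total duration is thus at most $C2^n\int\bar\varphi$.

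For the initial incomplete excursion there are two cases. If $\|h\|\ge2^{-n-4}$, it lasts at most $C2^n$. Otherwise it starts at some $x\ge\min I_n$. From there on $a\ge2^{-n}$, and it meets only walls of index at most $n$. So again it lasts at most $C2^n$.
\end{proof}

\section{Proof of Theorem \ref{thm:invariance}(ii)}\label{sec:proofinv}

We cut the disc into very small squares. On most of them, the return times are explicit sums of cosines, up to a small error. The term of highest frequency then spreads the square along the flow. All the estimates below are uniform in the disc and in the square.

\subsection{Choice of the scales}
For large $t$, set
\[
\eps=e^{-\omega(t)},\qquad l=\lceil6\,\omega(t)\rceil,\qquad\eta=16^{-l}\le\eps^{16}.
\]
Divide the fundamental domain into equal squares of side $\delta\in[\frac12\eps^{C_1},\eps^{C_1}]$, where $C_1$ is a large constant. We call a quantity \emph{moderate} if it is at most $\eps^{-C}$, with $C$ independent of $t$ and of $C_1$. For example, $t$, $1/\eta$ and $8^{3l}$ are moderate. We choose $C_1$ so large that $\delta$ times each moderate quantity appearing below tends to $0$.

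Call the $n$-th wall \emph{visible} if $2^{-n}\ge\eta$, and \emph{deep} if in addition $m_n>3l$. For visible walls, $2^n$, $1/r_n$ and $1/\lambda_n$ are moderate. Let $n_0$ be the largest integer with $C_02^{n_0}\le t/2$. By \eqref{eq:m}, $m_{n_0}/\omega(t)\to\infty$. Hence the wall $n_0$ is deep, and $q_{n_0}$ eventually exceeds any fixed power of $1/\eps$.

A value $h\in[-\frac12,\frac12]$, considered modulo $1$, is \emph{exceptional} in either of two cases:
\begin{itemize}
\item $|h|\le\eta$;
\item for some deep $n$, we have $|h|\le2^{-n-3}$, and $h/\lambda_n$ is within $4^{1-3l}$ of $4^{-l}\Z$.
\end{itemize}
A square $Q$ of the grid is \emph{fast} if it meets $\{v\ge\eps^3\}$; then $v\ge\eps^3/2$ on $Q$. A fast square is \emph{good} if $H(z)+j\alpha$ is not exceptional for any $z\in Q$ and $0\le j\le3t$.

\begin{lemma}\label{lem:bad}
The fast squares that are not good have total area $o(\eps^2)$.
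\end{lemma}

\begin{proof}
The exceptional values coming from a deep wall $n$ have measure at most $C2^{-n}\eta$. The exceptional set is covered by intervals of total length $C\eta$ whose lengths have moderate inverses. So its $C\delta$-neighborhood also has measure at most $C\eta$. Hence, on the squares in question, $H$ takes its values in a set $E$ of measure at most $Ct\eta$.

Cover $\{v\ge\eps^3/2\}$ by $C\eps^{-6}$ squares of side $c\eps^3$. On each of these, one partial derivative of $H$ is at least $c\eps^3$ in modulus, so the part where $H\in E$ has area at most $C|E|$. The total area is at most $Ct\eps^{10}$.
\end{proof}

\subsection{The return times on a good square}
Let $T_N(z)$ be the $N$-th positive time at which the orbit of $z$ meets $\Sigma$. Put $A_n=\frac12\beta^2r_n2^n$.

\begin{lemma}\label{lem:model}
Let $Q$ be a good square and $1\le N\le3t$. There are a constant $\tau_N$ and integers $0\le k_{N,n}\le N$ such that, uniformly for $z\in Q$,
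\[
T_N(z)=T_N^*(H(z))+o(1),\qquad T_N^*(h):=\tau_N+\sum_{n\ \mathrm{deep}}k_{N,n}A_n\cos2\pi q_nh .
\]
If $T_N>t/2$ somewhere on $Q$, then $k_{N,n_0}\ge1$.
\end{lemma}

\begin{proof}
For deep $n$, let $\Psi_n$ be the function of Lemma \ref{lem:passage}, transported to the $n$-th wall. Let $\Psi_0=1-\sum_n\Psi_n$. Then $T_N$ is the sum of the integrals of $\Psi_0$ and of the $\Psi_n$ along the orbit up to time $T_N$.

\emph{The regular part.} The excursions involved have values $h_j=H(z)+j\alpha$, $0\le j<N$, with $\|h_j\|>\eta$. They meet only visible walls. By Lemma \ref{lem:long}, $T_N\le Ct/\eta$. By Lemmas \ref{lem:wall}, \ref{lem:passage} and \ref{lem:long}, their speed on $\supp\Psi_0$ is at least $c\eta2^{-3l}$. The gradient of $\Psi_0$ is moderate. By Lemma \ref{lem:weighted}, the integral of $\Psi_0$ has moderate gradient on $Q$. It is therefore constant on $Q$ up to $o(1)$.

\emph{The slow spots.} Fix $j$ and a deep $n$. Whether $\|h_j\|<2^{-n-4}$ does not depend on $z\in Q$, because the values $\pm2^{-n-4}$ are exceptional. If this inequality fails, then $\Psi_n$ vanishes on the excursion, by Lemma \ref{lem:passage}(i). If it holds, the integral of $\Psi_n$ over the complete excursion is positive and equals
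\begin{equation}\label{eq:pass}
A_n\cos2\pi q_nh_j+r_n2^n\Theta_n(h_j/\lambda_n)+O(2^nm_n^{-16}).
\end{equation}

The excursion with $j=0$ is incomplete, since it starts at $z$. The arc of Lemma \ref{lem:passage}(ii) has speed at most $C2^{-n}m_n2^{-l}<\eps^3/2$, so it does not contain $z$. Hence the integral of $\Psi_n$ over this incomplete excursion is either $0$ or the full value \eqref{eq:pass}. By continuity, the same alternative holds throughout $Q$.

Let $k_{N,n}$ be the number of indices $j$ that contribute \eqref{eq:pass}. The last assertion of the lemma follows from Lemma \ref{lem:long} and the choice of $n_0$.

\emph{The errors.} The terms $\Theta_n$ add up to a function with moderate Lipschitz constant, which is constant on $Q$ up to $o(1)$. For deep $n$ we have $m_n\ge\max(2^{n/4},t^{1/4})$. So the error terms in \eqref{eq:pass} add up to at most $Ct\sum_n2^{-n}t^{-2}=o(1)$. Finally, by \eqref{eq:q}, replacing $h_j$ by $H(z)$ in all the cosines costs at most
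\[
Ct^2\sum_{n\ \mathrm{deep}}\frac{2^n}{q_n}\le Ct^2\sum_{m\ge t^{1/4}}m^44^{-m}=o(1).\qedhere
\]
\end{proof}

Because each $q_n$ is a denominator of $\alpha$, repeated passages through one wall add up with the same phase. They cannot cancel each other.

\subsection{Computation of the averages}
Let $F=W\cdot\nabla f$. By a partition of unity, we may assume that $f$ is supported in an embedded flow box $\{\phi_s(h):h\in\Sigma',\ s_1<s<s_2\}$ over an open arc $\Sigma'\subset\Sigma$. Let $\tilde f(h,s)=f(\phi_s(h))$ on $\Sigma'\times(s_1,s_2)$, extended by zero. For large $t$,
\begin{equation}\label{eq:unfold}
F(\phi_tz)=\sum_{1\le N\le3t}\partial_s\tilde f\bigl(H(z)+N\alpha,\ t-T_N(z)\bigr).
\end{equation}
Since $T_{N+1}-T_N\ge\frac12$, only boundedly many terms are non-zero at each point.

\begin{lemma}\label{lem:square}
For every good square $Q$, we have $\int_QF\circ\phi_t=o(|Q|)$.
\end{lemma}

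\begin{proof}
On $Q$, one partial derivative of $H$ is at least $c\eps^3$ in modulus, and it is constant up to a factor $1+o(1)$. Slice $Q$ into segments in that direction. Each segment is mapped by $H$ onto an interval $I$ with $|I|\ge c\delta\eps^3$, with almost constant Jacobian. Fix $h_*\in I$ and put $f_N=\tilde f(h_*+N\alpha,\cdot)$. By \eqref{eq:unfold} and Lemma \ref{lem:model}, it suffices to prove that
\begin{equation}\label{eq:goal}
\sum_N\int_If_N'\bigl(t-T_N^*(h)\bigr)\,dh=o(|I|).
\end{equation}
Here too, boundedly many terms are non-zero at each $h$. Only those $N$ for which $T_N>t/2$ somewhere on $Q$ contribute. For such an $N$, let $n=n(N)\ge n_0$ be the largest index with $k:=k_{N,n}\ge1$.

Put $\theta_n=A_n^{-1/3}$. Since $A_n\ge c2^n/n^2$, we have $\sum_{n\ge n_0}\theta_n=o(1)$. Let $\xi_n(h)\in[0,1]$ be a smooth cutoff with $|\xi_n'|\le Cq_n/\theta_n$. We take it equal to $0$ where $|\sin2\pi q_nh|\le\theta_n$, and to $1$ where $|\sin2\pi q_nh|\ge2\theta_n$. Since $q_{n_0}|I|\to\infty$, the set of $h\in I$ where some $\xi_n$ with $n\ge n_0$ differs from $1$ has measure at most $C|I|\sum_{n\ge n_0}\theta_n=o(|I|)$. So we may insert the factor $\xi_{n(N)}$ in the $N$-th integral of \eqref{eq:goal}.

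We have $t\le C2^n$. Hence the terms of $T_N^*$ with index below $n$ have first derivative at most $C4^nq_{n-1}$ and second derivative at most $C4^nq_{n-1}^2$. By \eqref{eq:q}, on $\supp\xi_n$,
\[
|(T_N^*)'|\ge c\,kA_nq_n\theta_n,\qquad|(T_N^*)''|\le C\,kA_nq_n^2 .
\]
It follows that
\[
\Bigl|\frac{\xi_n}{(T_N^*)'}\Bigr|\le\frac C{q_n},\qquad\Bigl|\Bigl(\frac{\xi_n}{(T_N^*)'}\Bigr)'\Bigr|\le\frac C{A_n\theta_n^2}=C\theta_n .
\]
One integration by parts now gives
\[
\Bigl|\int_I\xi_n\,f_N'(t-T_N^*)\,dh\Bigr|\le C\theta_n\int_I|f_N(t-T_N^*)|\,dh+\frac C{q_{n_0}} .
\]
The sum over $N$ is at most $C|I|\max_{n\ge n_0}\theta_n+Ct/q_{n_0}=o(|I|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:invariance}(ii)]
Let $B$ be a disc with radius in $[\eps,1/4]$. Fix a smooth $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$. Set
\[
\chi_t=\chi\bigl(\log(1/v)/\omega(t)\bigr),
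\]
with $\chi_t=1$ on $\cS$.

On $\supp\chi_t$ we have $v\le\eps^2$. The function $\log v$ is uniformly Lipschitz along orbits, so $|W\cdot\nabla\chi_t|\le C/\omega(t)$. Since $F\circ\phi_t=W\cdot\nabla(f\circ\phi_t)$, the divergence theorem gives
\[
\Bigl|\int_B\chi_t\,F\circ\phi_t\Bigr|\le\|f\|_\infty\Bigl(\eps^2\,\mathrm{length}(\partial B)+\frac{C|B|}{\omega(t)}\Bigr)=o(|B|).
\]

The function $1-\chi_t$ is supported in the union of the fast squares, and it varies by $o(1)$ on each of them. The squares meeting $\partial B$ have total area $o(|B|)$. By Lemma \ref{lem:bad}, so do the fast squares that are not good. Applying Lemma \ref{lem:square} to the good squares inside $B$, we obtain $\int_B(1-\chi_t)F\circ\phi_t=o(|B|)$.
\end{proof}

\section{Proof of Theorem \ref{thm:speed}}\label{sec:sard}

\subsection{The flux through slow regions}
The exponent $2$ in \eqref{eq:adm} comes from the following lemma. Its hypothesis says that the mass delivered into a square is at most the flux across the boundary of the square.

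\begin{lemma}\label{lem:sard}
Let $v\ge0$ be a Lipschitz function on $\T^2$. There are numbers $E_j\ge0$, indexed by the powers of two $j\ge4$, with $\sum_jE_j<\infty$ and the following property. Let $\nu$ be a finite measure carried by $\{v\le2^{-4j}\}$ such that
\[
\nu(Q)\le\int_{\partial Q}v
\]
for every open square $Q$ of side at most $3\cdot2^{-j}$. Then $\nu(\T^2)\le E_j/j^2$.
\end{lemma}

\begin{proof}
We consider half-open dyadic squares $Q$ of side $r=2^{-k}$, of \emph{generation} $k\in[j,4j]$. Write $D(Q)=\nu(Q)/|Q|$, and let $3Q$ be the concentric square of side $3r$. If $\nu(Q)>0$, then $v\le Cr$ on $3Q$, and hence $D(Q)\le C$. Put $\Phi(s)=\min(s,1/s)$ and $\Phi(0)=0$, so that $\sum_{k\in\Z}\Phi(2^ks)\le4$.

\emph{Step 1: a local inequality.} We claim that, for every $\lambda>0$,
\begin{equation}\label{eq:local}
|Q|\min\Bigl(\lambda,\frac{D(Q)}\lambda\Bigr)\le C\int_{3Q}\Phi\Bigl(\frac v{\lambda r}\Bigr).
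\end{equation}
We may assume $\nu(Q)>0$. Put $w=\lambda r$, and let $L$ be the boundary of a concentric square with side in $(2r,3r)$. If $v\le w$ on $L$, then
\[
\int_L\Phi(v/w)=\frac1w\int_Lv\ge\frac{\nu(Q)}w .
\]
Otherwise $v=v_0>w$ at some point of $L$, where $v_0\le Cr$. Then $v\in[v_0/2,2v_0]$ on an arc of $L$ of length $cv_0$. On this arc $\Phi(v/w)\ge w/(2v_0)$, so $\int_L\Phi(v/w)\ge cw$. Integrating over the side length proves \eqref{eq:local}.

Summing \eqref{eq:local} over the dyadic squares $Q'\subset Q$ of generation at most $4j$ gives
\begin{equation}\label{eq:carleson}
\sum_{Q'\subset Q,\ D(Q')\ge\lambda^2}\lambda|Q'|\le C|Q| .
\end{equation}

\emph{Step 2: a bound on the densities.} For $1\le m\le2j$, let $D^*(m)$ be the largest density of a square of generation in $[j,4j-m]$. Let $m\le j$, and choose $Q$ of generation at most $4j-2m$ with density $D=D^*(2m)$. Suppose $D>0$.

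In each of the next $m$ generations, the subsquares of density at least $D/2$ carry at least half of $\nu(Q)$. Their densities are at most $D^*(m)$, so their total area is at least $D|Q|/(2D^*(m))$. Applying \eqref{eq:carleson} with $\lambda^2=D/2$, we get
\[
D^*(2m)^{3/2}\le CD^*(m)/m .
\]
Thus $x_m=m^2D^*(m)$ satisfies $x_{2m}^{3/2}\le Cx_m$. Since $x_1\le C$, the numbers $x_m$ are bounded along powers of two, by a constant independent of $j$ and $\nu$. Taking $m=2j$, we find $D(Q)\le C/j^2$ for all squares of generation in $[j,2j]$.

\emph{Step 3: summation.} Take $\lambda=1/j$. For these squares, the left-hand side of \eqref{eq:local} is at least $cj\,\nu(Q)$. Summing over all squares of generation $j\le k<2j$ yields
\[
j^2\nu(\T^2)\le C\int_{\T^2}\sum_{k=j}^{2j-1}\Phi(j2^kv)=:E_j .
\]
The numbers $j2^k$, with $j$ a power of two and $j\le k<2j$, are distinct powers of two. Therefore $\sum_jE_j\le4C$.
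\end{proof}

\subsection{Lipschitz fields}
Let $L$ be the boundary of a square. The points whose orbits meet $L$ during $[0,t]$ form a set of area at most $2t\int_Lv$. Indeed, during a short time $\tau$, the points that meet $L$ fill an area at most $2\tau(\int_Lv+o(1))$, and the flow preserves area.

Let $j\ge j_0$ be a power of two, with $j_0$ a large power of two depending on $\sigma_0$ and $W$. For $t>0$, let $E$ be the set of $z$ with $v(z)\ge\sigma_0$ whose orbit enters $\{v\le2^{-4j}\}$ by time $t$. Let $\nu$ be the image of the area on $E$ under the first entry map, divided by $2t$.

If a square of side at most $3\cdot2^{-j}$ has positive $\nu$-mass, then $v<\sigma_0$ on it. The orbits in question start outside it, so they must cross its boundary. Hence $\nu$ satisfies the hypothesis of Lemma \ref{lem:sard}, and $|E|\le2tE_j/j^2$.

Let $j(t)$ be the least power of two $j\ge j_0$ with $2tE_j\le\delta j^2$. This function is finite and non-decreasing. Moreover, $j(t)>j\ge j_0$ forces $t>\delta j^2/(2E_j)$. Therefore
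\[
\int_1^\infty\frac{j(t)^2}{t^2}\,dt\le j_0^2+\sum_{j\ge j_0}4j^2\,\frac{2E_j}{\delta j^2}<\infty .
\]
The first part of Theorem \ref{thm:speed} holds with $J(t)=4j(t)\log2$.

\subsection{Fields of class $C^{1,\gamma}$}
Let $0<\sigma\le\min(1,\sigma_0/2)$ and $r=\sigma^{1/(1+\gamma)}$. Restrict a component $f$ of $W$ to a circle parallel to an axis, and cut the circle into intervals of length comparable to $r$. On each interval there are two cases. If $f'$ vanishes somewhere, then $\int|f'|\le Cr^{1+\gamma}=C\sigma$. Otherwise $f$ is monotone, and $\int_{\{|f|\le2\sigma\}}|f'|\le4\sigma$. Hence
\[
\int_{\{v\le2\sigma\}}|\nabla W|\le C\sigma/r=C\sigma^{\gamma/(1+\gamma)} .
\]
Along orbits, $|\frac d{ds}\log v|\le|\nabla W|$. So if the speed drops from $2\sigma$ to $\sigma$, the integral of $|\nabla W|\mathbf 1_{\{v\le2\sigma\}}$ along the orbit is at least $\log2$. By Markov's inequality, the points for which this happens before time $t$ have area at most $Ct\sigma^{\gamma/(1+\gamma)}$. Taking $\sigma=c(1+t)^{-1-1/\gamma}$ completes the proof of Theorem \ref{thm:speed}. \qed

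\section{Proof of Theorem \ref{thm:D}}\label{sec:D}

As in \cite{LL}, we use a test function that is adapted to the time $t$ and is almost reproduced by the flow. Suppose that $\int_0^\infty\Gamma<\infty$. Then $\liminf_{t\to\infty}\Gamma(t)=0$, so the flow is ergodic. In particular, $W\ne0$ almost everywhere, and the mean $\bar W$ of $W$ is non-zero. On $\R^2$ we can write $H(z)=\bar W^\perp\cdot z+\psi(z)$, with $\psi$ periodic.

For $k=a\bar W+b\bar W^\perp\in\Z^2\setminus\{0\}$, the function
\[
f=\exp\bigl(2\pi i(a\bar W\cdot z+bH)\bigr)
\]
is well defined on $\T^2$ and non-constant. It satisfies
\[
f\circ\phi_t=f\,e^{2\pi ia|\bar W|^2t}\exp\Bigl(2\pi ia\int_0^tF\circ\phi_s\,ds\Bigr),\qquad F=\bar W\cdot(W-\bar W).
\]
By ergodicity, $a\neq0$. The function $F$ is Lipschitz with mean zero, so
\[
\Bigl\|\int_0^tF\circ\phi_s\,ds\Bigr\|_2^2\le2t\,\|F\|_{\dot H^1}^2\int_0^\infty\Gamma\le Ct .
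\]
By Minkowski's theorem we can choose $k$ with $|a|\le c/\sqrt t$ and $|b|\le C\sqrt t$, with $c$ as small as we like. Then $|\int(f\circ\phi_t)\bar f|\ge\frac12$ and $\|\nabla f\|_2^2\le Ct$.

As $t\to\infty$ we have $a\to0$, and hence $|b|\to\infty$. On $[0,1]^2$ the function $H$ is $C^1$ with $\nabla H\ne0$ almost everywhere, so its distribution is absolutely continuous. The Riemann--Lebesgue lemma gives $\int f\to0$. Testing with $f-\int f$, we get $\Gamma(t)\ge c/t$ for large $t$. This contradicts the integrability of $\Gamma$. \qed

\appendix
\section{Proof of Lemmas \ref{lem:sep} and \ref{lem:weighted}}\label{app}

The computation is the one in \cite[Appendix A]{LL}, written in terms of $Z$; see also \cite{BCM}. Suppose that $W$ is smooth and non-zero near an orbit arc. Since $W\cdot\nabla H=0$ and $Z\cdot\nabla H=1$, the commutator $[W,Z]$ is parallel to $W$. Differentiating $\det(W,Z)=1$ along $Z$ shows that $[W,Z]=(\dv Z)W$. Hence
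\begin{equation}\label{eq:frame}
D\phi_s\,W=W\circ\phi_s,\qquad D\phi_s\,Z=Z\circ\phi_s-S(s)\,W\circ\phi_s,\qquad S(s)=\int_0^s\dv Z\circ\phi_{s'}\,ds' .
\end{equation}
Note also that $|\dv Z|\le C|\nabla W|/v^2$.

\begin{proof}[Proof of Lemma \ref{lem:sep}]
Suppose first that $W$ is smooth. By \eqref{eq:frame}, $\|D\phi_s\|\le C(1+s)\sigma^{-2}$ at every point whose speed stays above $\sigma/4$ up to time $s$.

Apply this to the points of the segment $[z,z']$. As long as their speeds stay above $\sigma/4$, their orbits remain within $Cc\,\sigma$ of the orbit of $z$. For small $c$, this forces their speeds to stay above $\sigma/2$. By continuity, the bound on $D\phi_s$ holds on the whole segment up to time $t$, which proves the lemma.

For a Lipschitz field, apply this to mollifications of $W$, with $\sigma/2$ in place of $\sigma$, and pass to the limit.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:weighted}]
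Clearly $W\cdot\nabla R=-\Psi$. The final curve is tangent to $Z$, so \eqref{eq:frame} gives $Z\cdot\nabla T=S(T)$. Therefore
\[
Z\cdot\nabla R=\int_0^T\Bigl((Z\cdot\nabla\Psi)\circ\phi_s-S(s)\frac d{ds}\Psi\circ\phi_s\Bigr)ds+S(T)\,\Psi\circ\phi_T=\int_0^T\dv(\Psi Z)\circ\phi_s\,ds,
\]
after an integration by parts. The last integrand is at most $\|\nabla\Psi\|_\infty/\sigma+C/\sigma^2$ in modulus. The lemma follows from $|\nabla R|\le v\,|Z\cdot\nabla R|+|W\cdot\nabla R|/v$.
\end{proof}

\end{document}
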